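# Steady water waves shaped like piles of discs: trapped bubbles and asymmetric solitary waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider steady gravity water waves with constant vorticity and no surface tension over a flat bed, allowing the free boundary to be disconnected. We prove that every non-degenerate equilibrium of frictionless unit discs piled on a floor is a limit of such waves, solitary or periodic, as the dimensionless gravity tends to zero. Each disc becomes a body of rotating fluid, each contact a thin neck whose width is proportional to the contact force, and each cavity an air bubble. For every $b\ge1$, this yields solitary waves with exactly $b$ bubbles whose outer surface has no axis of symmetry, and periodic waves with $b$ bubbles per period, all at atmospheric pressure.

## 1. Introduction and main results

Let $\delta\in(0,1/2)$ and $L\in(2,+\infty]$. We write $z=x+iy$, and denote by $\mathcal C$ the cylinder $\mathbb C/L\mathbb Z$ if $L$ is finite and the plane otherwise. For $g>0$, we look for a connected open set $\Omega\subset\mathcal C$, bounded below by the bed $\mathcal B=\{y=-\delta\}$ and elsewhere by a free boundary $\mathcal S$, and for a function $\psi$ such that

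$$
\left\{
\begin{aligned}
-\Delta\psi&=2 &&\text{in }\Omega,\\
\psi&=\delta-\delta^2&&\text{on }\mathcal B,\\
\psi&=0&&\text{on }\mathcal S,\\
|\nabla\psi|^2+2g(y+P)&=1&&\text{on }\mathcal S.
\end{aligned}\right.
\tag{$W_g$}
$$

One component of $\mathcal S$, the *outer surface*, separates the fluid from the atmosphere. Each of the others encloses a *bubble*. The function $P$ is constant on each component and vanishes on the outer surface. When $L=\infty$, we also require that $\mathcal S$ approach $\{y=0\}$ and that $\psi$ approach $-y-y^2$ as $|x|\to\infty$, and we speak of a *solitary* wave.

The function $\psi$ is the stream function of a steady Euler flow with constant vorticity and pressure $\frac12-\frac12|\nabla\psi|^2-2\psi-gy$. Thus $gP$ is the excess of the pressure in a bubble over the atmospheric one. Our goal is to construct solutions with any number of bubbles and with no symmetry.

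The classical theory leaves little freedom in the shape of a solitary wave. If the surface is a graph and the flow has no stagnation, the wave is symmetric; see [4] for irrotational flows, and [9, 12] for flows with vorticity. In the periodic setting, asymmetric waves were obtained recently in [16].

Strong constant vorticity allows richer geometries. Overhanging periodic waves were constructed in [10, 1]. Computations in [13, 15, 6] show that, as $g\to0$, the fluid may organize itself into rigidly rotating discs. Dávila, del Pino, Musso and Wheeler [5] proved the existence of a symmetric solitary wave close to the union of a strip and *one* disc. The two are joined by a neck modelled on the hairpin domain of Hauswirth, Hélein and Pacard [8]. Our range $\delta<1/2$ is the one in [5], where configurations of several discs are left open.

None of these waves carries a bubble enclosed by the fluid. Solitary gravity waves with one small bubble, in an irrotational flow, were obtained in [3] by desingularizing a point vortex. Related chains and necklaces of discs, without gravity or a bed, appear in Serrin's overdetermined problem [5, 2].

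One is then led to ask which arrangements of discs can be realized by water waves, and whether solutions of $(W_g)$ are subject to any restriction of connectivity or symmetry. We show that the arrangements are governed by the statics of granular piles.

A *pile* consists of $m\ge1$ closed unit discs in $\mathcal C\cap\{y\ge0\}$, with disjoint interiors and centres $c^0=(c_1^0,\dots,c^0_m)\in\mathbb C^m$. The floor $\{y\le0\}$ and the discs are the *bodies*, numbered $0,1,\dots,m$. We assume that their union is connected, and we call *cavities* the bounded components of its complement.

A *contact* is a point $e$ where two bodies touch. It has two *ends* $e^-,e^+$, one on each body. We denote by $j(a)$ the body carrying the end $a$, by $a'$ the opposite end, and by $A_j$ the set of ends on body $j$. For $c$ near $c^0$, we define a gap $\Gamma_e(c)$ and unit vectors $\nu_{e^+}(c)=-\nu_{e^-}(c)$ as follows.

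- For a contact with the floor, we take $j(e^-)=0$, $\Gamma_e=\operatorname{Im}c_{j(e^+)}-1$ and $\nu_{e^-}=i$.
- For a contact between discs, we write $c_{j(e^+)}+k_eL-c_{j(e^-)}=(2+\Gamma_e)\,\nu_{e^-}$, where $k_e\in\mathbb Z$ selects the copy that makes the contact.

We set $k_eL=0$ for contacts with the floor and when $L=\infty$.

Assign a real number $P$ to each cavity, and the value $0$ to the unbounded component. Let $\pi\tau_a$ be the value of $P$ on the right of the contact minus its value on the left, when looking in the direction $\nu_a$. Then $\tau_{a'}=-\tau_a$, and $\sum_{a\in A_j}\tau_a=0$ for $j\ge1$. Writing $f_a=f_e$ for both ends of $e$, consider the system

$$
\Gamma_e(c)=0\ \text{ for all } e,\qquad i+\sum_{a\in A_j}(f_a-i\tau_a)\,\nu_a(c)=0\ \text{ for } j=1,\dots,m. \tag{1.1}
$$

It says that each disc is at rest under its unit weight, the normal contact forces $f_e$, and the air pressure $P/\pi$.

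**Definition 1.1.** The pile is *balanced* if (1.1) has a solution $(c^0,f^0)$ with $f^0_e>0$ for all $e$. It is *non-degenerate* if, in addition, the linearization of (1.1) at $(c^0,f^0)$ has only the solutions $\dot f=0$, $\dot c_1=\dots=\dot c_m\in\mathbb R$.

Our main result is the following.

**Theorem 1.2.** *Given a balanced non-degenerate pile, there exists $g_\star>0$ such that, for every $g\in(0,g_\star)$, problem $(W_g)$ has a smooth solution $(\Omega_g,\psi_g)$ with exactly one bubble for each cavity, on which $P$ takes the assigned value. Moreover, as $g\to0$:*

1. *each component of the free boundary converges, in the Hausdorff distance, to the boundary of the corresponding component of the complement of the bodies;*
2. *$\psi_g\to-y-y^2$ in $\{-\delta<y<0\}$, and $\psi_g\to\frac12(1-|z-c_j^0|^2)$ in the interior of the $j$-th disc, locally uniformly;*
3. *for each contact $e$ there are points $z_{e,g}\to e$ such that $(\Omega_g-z_{e,g})/(f_e^0g)$ converges locally to the hairpin $\{\nu_{e^+}(t+\sinh t):|\operatorname{Im}t|<\pi/2\}$.*

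The simplest examples are a single disc, which is the case of [5], and a vertical column. Our interest lies in piles with cavities, which give the next two statements.

**Corollary 1.3.** *For every $b\ge1$ and all small $g>0$, there is a solitary solution of $(W_g)$ with exactly $b$ bubbles whose outer surface is not symmetric about any vertical line.*

**Corollary 1.4.** *For every $b\ge1$ there is $L<\infty$ such that, for all small $g>0$, problem $(W_g)$ has a solution with $P\equiv0$ and exactly $b$ bubbles per period. If $b\ge3$, its outer surface is not symmetric about any vertical line.*

To our knowledge, neither asymmetric solitary pure gravity waves with constant vorticity, nor waves of this kind with arbitrary connectivity, were previously known.

The proof is a Lyapunov–Schmidt reduction. The three building blocks are those of [5]. Balancing forces along a graph goes back to Kapouleas [11]. As in Traizet's method [14], we open the nodes of an abstract Riemann surface and solve a period problem at the end.

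Unlike [5], we do not move the boundary. The unknown is a *flat metric* on the abstract surface, and the Bernoulli condition becomes a nonlocal equation for its boundary values. In this formulation the linearized operator is essentially the identity on the necks, so no linear theory on the hairpin is needed. This is what lets us treat arbitrary piles.

We stress two limitations. The bubbles in Corollary 1.3 have pressure slightly below the atmospheric one, and our construction cannot avoid this (Remark 6.2). Also, we do not address whether a solitary wave with constant vorticity and *connected* free boundary must be symmetric.

### Organization of the paper

Sections 2–5 contain the proof of Theorem 1.2. Section 2 builds the surface and an approximate solution. Section 3 inverts the linearized operator up to finitely many multipliers, and Section 4 solves the projected nonlinear problem. Section 5 chooses the parameters and proves that the resulting domain is embedded. Section 6 constructs piles and proves the corollaries.

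## 2. The approximate solution

### 2.1. The surface

For $j\ge1$, let $D_j$ be a copy of the closed unit disc. Let $D_0=\{-\delta\le\operatorname{Im}\zeta\le0\}/\ell\mathbb Z$; if $L=\infty$, both the quotient and the parameter $\ell$ are omitted. We call $\zeta_j$ the coordinate on $D_j$, and $S_j$ the unit circle ($j\geq1$) or the upper boundary ($j=0$). The functions

$$\psi_0=-\operatorname{Im}\zeta_0-(\operatorname{Im}\zeta_0)^2,\qquad \psi_j=\tfrac12(1-|\zeta_j|^2)$$

satisfy $-\Delta\psi_j=2$ in $D_j$, together with $\psi_j=0$ and $-\partial_n\psi_j=1$ on $S_j$. Here $n$ is the outer normal.

Our parameters are $\xi=(\ell,c,(p_a),(f_e))$, where $p_a\in S_{j(a)}$ is regarded as a real number if $j(a)=0$. We put $c_0=0$. Let $\xi^0$ be given by $\ell=L$, $c=c^0$, $f=f^0$, and

$$p_a=\nu_a(c^0)\ \text{ if } j(a)\ge1,\qquad p_a=\operatorname{Re}c^0_{j(a')}\ \text{ if } j(a)=0 .$$

We let $\xi$ vary in a small closed ball $\mathcal V$ around $\xi^0$, within the hypersurface $\operatorname{Re}c_1=\operatorname{Re}c_1^0$. Throughout, $g$ is small, and all constants are independent of $g$ and of $\xi\in\mathcal V$.

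Set $(n_a,\kappa_a)=(p_a,1)$ if $j(a)\ge1$, and $(n_a,\kappa_a)=(i,0)$ if $j(a)=0$. Define a coordinate $w_a$ near $p_a$ by

$$\zeta_{j(a)}=p_a-\frac{n_aw_a}{1+\kappa_aw_a/2}.$$

In this coordinate, $D_{j(a)}$ is $\{\operatorname{Re}w_a\ge0\}$, and $\psi_{j(a)}=\operatorname{Re}w_a+O(|w_a|^2)$. Fix $\rho\in(0,1/10)$ so small that the half-discs $\{|w_a|\le2\rho\}$ are disjoint and avoid the bed.

Let $\varepsilon_e=f_eg/2$. Remove from each $D_j$ the half-discs $\{|w_a|\le\varepsilon_e^2/(2\rho)\}$, and call the remainder $D_j^*$. Then identify the half-annuli around $p_{e^-}$ and $p_{e^+}$ by

$$w_{e^-}w_{e^+}=\varepsilon_e^2 .$$

We obtain a bordered Riemann surface $\Sigma$, with *necks* $N_e=\{|w_{e^\pm}|<2\rho\}$. Its boundary consists of the bed and a free part $S$. The *waists* $\gamma_e=\{|w_{e^\pm}|=\varepsilon_e\}$ cut $\Sigma$ into pieces $\Sigma_j\subset D_j^*$.

Topologically, $\Sigma$ is the union of the strip and the discs, with each contact widened into a bridge. Hence the components of $S$ correspond bijectively to the components of the complement of the bodies. This defines $P$ as a locally constant function on $S$.

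When working in one neck, we fix an end $a$ and write $w,\kappa,j,\varepsilon$ for $w_a,\kappa_a,j(a),\varepsilon_e$. Primes refer to $a'$. In the coordinate $t=\log(w/\varepsilon)$, the neck is a rectangle of height $\pi$ and length $O(|\log g|)$. We set $r=|w|+|w'|\ge2\varepsilon$ on the necks and $r=1$ elsewhere.

### 2.2. The metric and the norms

On $N_e$ consider the holomorphic form

$$
\omega_a=\frac{(w+w'+2\varepsilon)\,dt}{(1+\kappa w/2)^2(1+\kappa'w'/2)^2}
=-\bar n_a\,\frac{(1+\varepsilon/w)^2}{(1+\kappa'w'/2)^2}\,d\zeta_j .\tag{2.1}
$$

It satisfies $\omega_{a'}=-\omega_a$. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,\rho]$ and to $0$ on $[3\rho/2,\infty)$. We define a smooth conformal length element $\lambda$ on $\Sigma$ by

$$\lambda=|\omega_a|^{\chi(|w|)}\,|d\zeta_j|^{1-\chi(|w|)}\ \text{ on } N_e\cap\Sigma_j,\qquad \lambda=|d\zeta_j|\ \text{ on the rest of }\Sigma_j .$$

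On $\Sigma$, the symbols $\Delta$ and $\partial_n$ refer to $\lambda$.

Let $\sigma_j=|d\zeta_j|/\lambda$ on $D_j^*$. Let $\chi_j$ be equal to $\chi(|w'|)$ on the necks attached to $D_j$, to $1$ on the rest of $D_j^*$, and to $0$ elsewhere. In particular, $\chi_j=1$ on $\Sigma_j$.

We cover $\Sigma$ by overlapping *cells* of fixed size, in the coordinate $t$ on the necks and in the coordinates $\zeta_j$ elsewhere. Hölder norms on a cell are taken in these coordinates, so local elliptic estimates [7, Chapters 6, 8 and 9] hold on cells with uniform constants. On each cell, $r$ is comparable to a constant.

Let $X$ be the Banach algebra of functions on $S$ for which the supremum $\|\cdot\|_X$ of the $C^{1/3}$ norms on the cells is finite. We write $\|h\|_3=\max_j\|h\|_{L^3(\Sigma_j)}$. If $L=\infty$, the $L^3$ norm on the strip means the supremum of the norms over pieces of unit length, and linear problems are always solved in the class of bounded functions.

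The approximate stream function is

$$\Psi=\sum_{j=0}^m\chi_j\psi_j .$$

It vanishes on $S$ and equals $\delta-\delta^2$ on the bed. The next proposition measures its error.

**Proposition 2.1.** *The function $R=2+\Delta\Psi$ is supported in the necks, and*
$$\|R\|_3\le Cg^{2/3},\qquad \|\partial_n\Psi+1\|_X\le Cg .$$

We first collect the properties of $\lambda$.

**Lemma 2.2.** *The curvature of $\lambda$ is $O(g)$ and is supported in the necks, where $\lambda\asymp r|dt|$. Moreover,*
$$
\sigma_j\asymp1\ \text{ and }\ \sigma_j=1+O(g/r)\ \text{ on }\Sigma_j,\qquad \sigma_j=O(g^2/r^2)\ \text{ on }D_j^*\setminus\Sigma_j,\tag{2.2}
$$
*with the same upper bounds for the derivatives on cells, and*
$$\Big\|\sum_j\chi_j\sigma_j-1\Big\|_X\le Cg.\tag{2.3}$$
*Finally, if $\varphi$ is a function on $D_j$ with $\varphi=0$ on $S_j$ and $|\nabla\varphi|\le1$, then*
$$\Delta(\chi_j\varphi)=\chi_j\sigma_j^2\,\Delta_{\zeta_j}\varphi+O(g^2),\tag{2.4}$$
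*with an error supported in the necks.*

*Proof.* For $|w|\ge\varepsilon$ and $\operatorname{Re}w\ge0$, we have $1\le|1+\varepsilon/w|\le2$ and $|w|\asymp r$. Also, $|dw'|=\varepsilon^2|w|^{-2}|dw|$. Together with (2.1), this gives (2.2) and $\lambda\asymp r|dt|$. The metrics $|\omega_a|$ and $|d\zeta_j|$ are flat, and their ratio is $1+O(g)$ in $C^2$ where they are interpolated. This gives the bound on the curvature.

Outside $\{|w|,|w'|\le\rho\}$, estimate (2.3) follows from (2.2). Inside this set, $w$ and $w'$ are imaginary on $S$, and therefore

$$\lambda=\frac{|d\zeta_j|}{1+\kappa'|w'|^2/4}+\frac{|d\zeta_{j'}|}{1+\kappa|w|^2/4}\quad\text{on } S.$$

Since $|w'|^2|dw|=\varepsilon^2|dw'|$, and symmetrically, the right side is $(1+O(g^2))(|d\zeta_j|+|d\zeta_{j'}|)$. The same holds after differentiation in $t$, which proves (2.3).

On the support of $d\chi_j$ we have $|w|\le Cg^2$ and $\sigma_j\le Cg^2$, and the derivatives of $\chi_j$ are bounded with respect to $\lambda$. Hence $\varphi$ and its $\lambda$-gradient are $O(g^2)$ there, and (2.4) follows. ∎

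*Proof of Proposition 2.1.* By (2.4) and (2.2), $R=2-2\sum\chi_j\sigma_j^2+O(g^2)=O(g/r)$, and $R=0$ outside the necks. Since $\int_g^1(g/r)^3\,r\,dr\le g^2$, the first bound follows. The second is (2.3), because $-\partial_n\Psi=\sum\chi_j\sigma_j$. ∎

We shall also use a barrier.

**Lemma 2.3.** *Let $\varphi$ be bounded, with $|\Delta\varphi|\le1$ in $\Sigma$ and $\varphi=0$ on $S$. If $\varphi=0$ on the bed, or if $\partial_n\varphi=0$ on the bed, then $|\varphi|\le Cr$.*

*Proof.* Let $B_j=\psi_j$ for $j\ge1$, let $B_0=-(\operatorname{Im}\zeta_0)^2-2\delta\operatorname{Im}\zeta_0$, and set $B=\sum\chi_jB_j$. Then $0\le B\le Cr$, and $\partial_nB=0$ on the bed. By (2.2) and (2.4), $-\Delta B\ge1/C$. The maximum principle gives $|\varphi|\le CB$. ∎

Let $v$ be the function such that $\Delta v$ is the curvature of $\lambda$, with $v=0$ on $S$ and $\partial_nv=0$ on the bed. Then $e^v\lambda$ is flat. By Lemmas 2.2 and 2.3, $v=O(g)$ in $C^1$ on every cell.

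## 3. Linear theory

For $\phi\in X$, let $H\phi$ be its harmonic extension to $\Sigma$ with zero normal derivative on the bed. For a function $h$ on $\Sigma$, let $Gh$ solve $-\Delta Gh=h$ and vanish on $\partial\Sigma$. We set

$$Th=-\partial_nGh|_S,\qquad K=4TH .$$

The operators $H_j,G_j,T_j,K_j$ are defined in the same way on $D_j$, with its Euclidean metric.

The linearized Bernoulli condition will turn out to be $\phi-K\phi=0$. This operator has an approximate kernel of dimension two on each disc. For $j\ge1$, we therefore fix a smooth function $\vartheta_j\ge0$ on $S_j$, not identically zero and supported outside the necks. For $\mu\in\mathbb C^m$, we put

$$M_j\mu_j=\vartheta_j\operatorname{Re}(\bar\mu_j\zeta_j),\qquad M\mu=\sum_{j=1}^mM_j\mu_j .$$

Terms involving $M_0$ are understood to be zero. This section is devoted to the following result.

**Proposition 3.1.** *There is a linear map $\mathscr R:X\to X\times\mathbb C^m$, of norm at most $C$, such that $(\phi,\mu)=\mathscr Rh$ solves*
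$$\phi-K\phi-M\mu=h .$$

The first lemma decouples $T$. Given $h$ on $\Sigma$, let $h_j$ be the function on $D_j$ equal to $\sigma_j^{-2}h$ on $\Sigma_j$ and to zero elsewhere.

**Lemma 3.2.** *On each cell, the $C^{1,1/3}$ norm of $Gh$ is at most $Cr\|h\|_3$. Moreover,*
$$\|Th\|_X\le C\|h\|_3,\qquad \Big\|Th-\sum_j\chi_j\sigma_jT_jh_j\Big\|_X\le Cg^2\|h\|_3 .$$

*Proof.* Assume $\|h\|_3=1$. By $W^{2,3}$ estimates, $G_jh_j$ is bounded in $C^{1,1/3}(D_j)$, and it vanishes on $\partial D_j$. Hence $\varphi=\sum\chi_jG_jh_j$ vanishes on $\partial\Sigma$ and has $C^{1,1/3}$ norm $O(r)$ on each cell.

By (2.4), $-\Delta\varphi=h+O(g^2)$, so Lemma 2.3 gives $|Gh-\varphi|\le Cg^2r$. In the coordinate of a cell, the Laplacian of $Gh-\varphi$ is $O(g^2r^2)$. Its $C^{1,1/3}$ norm on the cell is therefore $O(g^2r)$. To pass to $\partial_n$, we divide by the density of $\lambda$, which is comparable to $r$. Since $-\partial_n\varphi=\sum\chi_j\sigma_jT_jh_j$, all the claims follow. ∎

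Next we solve the model problems. Let $X_j=C^{1/3}(S_j)$.

**Lemma 3.3.** *The operator $I-K_0$ is invertible on $X_0$. If $j\ge1$ and $F\in X_j$, there is a unique pair $(k,\mu_j)\in X_j\times\mathbb C$ with $\int_{S_j}k\,\zeta_j\,|d\zeta_j|=0$ and*
$$k-K_jk-M_j\mu_j=F.$$
*In both cases, the solution operator is uniformly bounded.*

*Proof.* Each $K_j$ maps $L^\infty$ boundedly into $C^{1/2}$. On the strip, $K_0$ preserves positivity and $K_01=2\delta<1$. Thus $I-K_0$ is invertible on $L^\infty$, and hence on $X_0$.

On the disc, we have

$$G_j\zeta^l=\frac{(1-|\zeta|^2)\zeta^l}{4(l+1)}\quad(l\ge0),\qquad\text{so that}\qquad K_je^{il\theta}=\frac{2}{|l|+1}e^{il\theta}\quad(l\in\mathbb Z).$$

As $K_j$ is compact on $X_j$, the kernel of $I-K_j$ is spanned by $\cos\theta$ and $\sin\theta$. Its range consists of the functions orthogonal to them. Finally, the quadratic form $\int_{S_j}\vartheta_j\operatorname{Re}(\bar\mu_j\zeta_j)^2$ is positive definite. So there is exactly one $\mu_j$ for which $F+M_j\mu_j$ lies in the range. ∎

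*Proof of Proposition 3.1.* Let $\|h\|_X=1$. Using Lemma 3.3, solve

$$k_j-K_jk_j-M_j\mu_j=4T_j(Hh)_j\qquad\text{for } j=0,\dots,m,\tag{3.1}$$

and put $k=\sum\chi_j\sigma_jk_j$. Then $\|k\|_X+|\mu|\le C$. We claim that

$$\|(Hk)_j-H_jk_j\|_{L^3(D_j)}\le Cg^{1/2}.\tag{3.2}$$

Let $\varrho_j$ be the minimum of $1$ and the distance in $D_j$ to the points $p_a$, $a\in A_j$. Then $\varrho_j\asymp r$ on $\Sigma_j$. The function $Hk-H_jk_j$ is harmonic and bounded on $\Sigma_j$, with zero normal derivative on the bed if $j=0$. By (2.2), it is $O(g/r)$ on $S\cap\Sigma_j$. On the waists, where $r\asymp g$, it is $O(1)$.

The harmonic function $H_j(\varrho_j^{-1/2})$ is comparable to $\varrho_j^{-1/2}$. The maximum principle then gives

$$|Hk-H_jk_j|\le Cg^{1/2}\varrho_j^{-1/2}\quad\text{on }\Sigma_j,$$

and $\varrho_j^{-1/2}\in L^3$. The factor $\sigma_j^{-2}$ and the set $D_j\setminus\Sigma_j$ each contribute $O(g^{2/3})$ to the norm in (3.2). This proves the claim.

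By Lemma 3.2 and (3.2),

$$K(h+k)=\sum_j\chi_j\sigma_j\big(4T_j(Hh)_j+K_jk_j\big)+O(g^{1/2})\quad\text{in }X .$$

By (3.1), the sum equals $k-M\mu$, since $\chi_j\sigma_j=1$ on the support of $\vartheta_j$. Hence $\phi=h+k$ satisfies $\phi-K\phi-M\mu=h+O(g^{1/2})$. The map $h\mapsto(\phi,\mu)$ is thus an approximate right inverse, and a Neumann series turns it into an exact one. ∎

## 4. Nonlinear theory

Given $\phi\in X$, set $u=v+H\phi$. The metric $e^u\lambda$ is flat. The function

$$\psi=\Psi+G\big(R+2e^{2u}-2\big)\tag{4.1}$$

has Laplacian $-2$ with respect to this metric. It vanishes on $S$ and equals $\delta-\delta^2$ on the bed.

To define the height, we develop the metric. The function $\log(e^u/\sigma_j)$ is harmonic on $D_j^*$. For $j\ge1$, there is therefore a unique holomorphic function $Z_j$ on $D_j^*$ with

$$|dZ_j|=e^u\lambda,\qquad Z_j(0)=c_j,\qquad Z_j'(0)>0 .$$

For $j=0$, we work on the universal cover, and require $Z_0(-i\delta)=-i\delta$ and $Z_0'>0$ on the bed. This is possible because $\partial_nu=0$ there. Then $Z_0$ maps the bed into $\mathcal B$. If $L<\infty$, we have $Z_0(\zeta+\ell)=Z_0(\zeta)+\Lambda$ for some $\Lambda>0$.

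Let $Y=Y[\phi]$ be equal to $\operatorname{Im}Z_j$ on $S\cap\Sigma_j$, except on the parts $\{|\operatorname{Re}t|\le1\}$ of the necks. There we pass from $\operatorname{Im}Z_j$ to $\operatorname{Im}Z_{j'}$ by a convex combination with a fixed smooth cutoff in $\operatorname{Re}t$. The projected Bernoulli condition is

$$-\partial_n\psi=e^{\phi}\sqrt{1-2g(Y+P)-2M\mu}\qquad\text{on }S.\tag{4.2}$$

**Proposition 4.1.** *For small $g$ and every $\xi\in\mathcal V$, equation (4.2) has a solution with*
$$\|\phi\|_X+|\mu|\le Cg^{2/3}.$$
*For fixed $g$, the multiplier $\mu$ and, locally uniformly, the maps $Z_j$ and their derivatives depend continuously on $\xi$. If $L=\infty$, then $Z_0'\to1$, $Y\to0$ and $\psi-\psi_0\to0$ in $C^1$ at infinity.*

We need an estimate on the developing maps.

**Lemma 4.2.** *Let $\|\phi\|_X\le1$. Then*
$$dZ_j=e^{\Theta_j}d\zeta_j\ \text{ on }\Sigma_j\cap\{r\ge\rho\},\qquad dZ_j=-n_ae^{\Theta_a}\omega_a\ \text{ on }N_e\ \text{ for } a\in A_j,\tag{4.3}$$
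*where $|\Theta_j|+|\Theta_a|\le C|\log g|\,(\|\phi\|_X+g)$. Moreover, if also $\|\tilde\phi\|_X\le1$,*
$$\|Y[\phi]\|_X\le C,\qquad \|Y[\phi]-Y[\tilde\phi]\|_X\le C|\log g|\,\|\phi-\tilde\phi\|_X .$$

*Proof.* Each $\Theta$ is holomorphic, and its real part is $H\phi+O(g)$ in $C^{1/3}$ on every cell. By the maximum principle and boundary Hölder estimates, the $C^{1/3}$ norm of $H\phi$ on a cell is at most $C\|\phi\|_X$. By Privalov's theorem, the conjugate of a $C^{1/3}$ harmonic function is again $C^{1/3}$. So $\operatorname{Im}\Theta$ oscillates by at most $C(\|\phi\|_X+g)$ on each cell.

Now, $\operatorname{Im}\Theta_j$ vanishes at the centre of the disc, or on the bed if $j=0$. By (2.1), we can take $\Theta_a=\Theta_j+O(g)$ where both are defined. Every point of $D_j^*$ is reached from the centre, or from the bed, through $O(|\log g|)$ cells. This gives the bound on $\Theta$.

The same argument applies to the difference of the functions $\Theta$ associated with $\phi$ and $\tilde\phi$. We obtain

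$$|dZ_j|\le C\lambda,\qquad |dZ_j[\phi]-dZ_j[\tilde\phi]|\le C|\log g|\,\|\phi-\tilde\phi\|_X\,\lambda .$$

Integrating from the centre or from the bed, along paths of bounded $\lambda$-length, gives the estimates on $Y$. ∎

*Proof of Proposition 4.1.* By (4.1), $-\partial_n\psi=1+K\phi+\mathscr Q(\phi)$, where

$$\mathscr Q(\phi)=-\partial_n\Psi-1+T\big(R+2e^{2u}-2-4H\phi\big).$$

Thus (4.2) reads $\phi-K\phi-M\mu=\mathscr N(\phi,\mu)$, with

$$\mathscr N(\phi,\mu)=\mathscr Q(\phi)+1+\phi-M\mu-e^\phi\sqrt{1-2g(Y[\phi]+P)-2M\mu}.$$

Proposition 2.1 and Lemmas 3.2 and 4.2 give $\|\mathscr N(0,0)\|_X\le Cg^{2/3}$. They also show that, on a ball of small radius $s$, the Lipschitz constant of $\mathscr N$ is at most $C(s+g|\log g|)$.

Hence, for a large constant $C_1$ and small $g$, the map $h\mapsto\mathscr N(\mathscr Rh)$ is a contraction of the ball $\{\|h\|_X\le2C_1g^{2/3}\}$ into the ball of half the radius. If $h$ is its fixed point, $(\phi,\mu)=\mathscr Rh$ solves (4.2).

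Fix $g$ and let $\xi_k\to\xi$. The surfaces and their metrics converge smoothly. By compactness, a subsequence of the fixed points converges locally in $C^{1/4}$. All the operators above pass to the limit under this convergence, so the limit is a fixed point for $\xi$ in the larger ball. By uniqueness, the whole sequence converges. The asserted continuity follows.

Finally, let $L=\infty$. Any locally uniform limit $\phi_\infty$ of translates of $\phi$ towards infinity solves the same equation on the flat strip, without the terms $R$, $v$, $P$ and $M\mu$. There $\|Y\|_{X_0}\le C\|\phi_\infty\|_{X_0}$, so that

$$\|(I-K_0)\phi_\infty\|_{X_0}\le Cg^{2/3}\|\phi_\infty\|_{X_0}.$$

Lemma 3.3 gives $\phi_\infty=0$. The behaviour at infinity follows from local estimates. ∎

From now on, $(\phi,\mu)$ is this solution, and we set

$$\eta=g^{2/3}|\log g|,\qquad\text{so that}\qquad \eta^2=o(g).$$

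In (4.3) we now have $\Theta=O(\eta)$. By (2.1), $dZ_j=(1+O(\eta+g/r))\,d\zeta_j$ on $\Sigma_j$. Integration gives

$$Z_j=c_j+\zeta_j+O\big(\eta(1+|\zeta_j|)\big),\qquad \operatorname{Im}Z_j=\operatorname{Im}(c_j+\zeta_j)+O(\eta)\qquad\text{on }\Sigma_j.\tag{4.4}$$

## 5. Finite-dimensional reduction

We must choose $\xi$ so that the maps $Z_j$ fit together and $\mu=0$.

On $N_e$, the quotient $dZ_{j(e^-)}/dZ_{j(e^+)}$ is holomorphic and has modulus one. It is therefore a constant $e^{i\alpha_e}$. Let $o_e$ be the point $t=0$ of $N_e$, and set

$$\beta_e=Z_{j(e^-)}(o_e)-Z_{j(e^+)}(o_e)-k_eL,\qquad \mathcal F_j=\frac{i}{\pi g}\int_{S\cap\Sigma_j}M\mu\;dZ_j\quad(j\ge1).$$

Here $Z_0$ is evaluated on the lift near the real number $p_{e^-}$, and boundaries carry their positive orientation. By (4.3) and (4.4), uniformly in $\mathcal V$,

$$
\begin{gathered}
\Lambda=\ell+O(\eta),\qquad \alpha_e=\arg(-n_{e^-}/n_{e^+})+O(\eta),\\
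\beta_e=c_{j(e^-)}+p_{e^-}-c_{j(e^+)}-p_{e^+}-k_eL+O(\eta).
\end{gathered}\tag{5.1}
$$

The next lemma identifies $\mathcal F_j$ with the left side of the balance equation in (1.1).

**Lemma 5.1.** *For $j\ge1$, we have $\mathcal F_j=0$ if and only if $\mu_j=0$. Moreover,*
$$\mathcal F_j=i+\sum_{a\in A_j}(f_a-i\tau_a)\,n_a+O(\eta).\tag{5.2}$$
*If $\Lambda=L$ and $\alpha_e=\beta_e=0$ for all $e$, then $\sum_j\operatorname{Re}\mathcal F_j=0$.*

*Proof.* On the support of $\vartheta_j$ we have $dZ_j=(1+O(\eta))\,i\zeta_j\,d\theta$. Hence

$$-\pi g\operatorname{Re}(\bar\mu_j\mathcal F_j)=\int_{S_j}\vartheta_j\operatorname{Re}(\bar\mu_j\zeta_j)^2\,d\theta+O(\eta|\mu_j|^2)\ge|\mu_j|^2/C .$$

This proves the first claim.

Use $Z=Z_j$ as a local coordinate, and consider the momentum flux

$$\Xi=4(\psi_{\bar Z})^2\,d\bar Z+(1-4\psi)\,dZ .$$

Since $\psi_{Z\bar Z}=-1/2$, this form is closed, and it is continuous up to the boundary. Along a level curve of $\psi$, we have $4(\psi_{\bar Z})^2d\bar Z=-|\nabla_Z\psi|^2dZ$. By (4.2), it follows that

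$$\Xi=2\big(g(Y+P)+M\mu\big)\,dZ\quad\text{on }S.\tag{5.3}$$

Stokes' theorem on $\Sigma_j$ then gives

$$2\pi ig\,\mathcal F_j=\sum_{a\in A_j}\int_{\gamma_e}\Xi+2g\int_{S\cap\Sigma_j}(Y+P)\,dZ_j,\tag{5.4}$$

where $e$ is the contact of the end $a$.

The function $Y$ equals $\operatorname{Im}Z_j$ on $S\cap\Sigma_j$, except on arcs of length $O(g)$. By (4.4) and the estimate preceding it,

$$\int_{S\cap\Sigma_j}(Y+P)\,dZ_j=\oint_{S_j}(\operatorname{Im}\zeta_j+P)\,d\zeta_j+O(\eta)=-\pi+\pi\sum_{a\in A_j}\tau_an_a+O(\eta).$$

On the waist, $t=i\theta$ with $\theta$ running from $\pi/2$ to $-\pi/2$. There $\Psi=\operatorname{Re}(w+w')+O(g^2)$ in $C^1$. By (4.1) and Lemma 3.2, $\psi-\Psi=O(g^{5/3})$ in $C^1$. Therefore

$$2\psi_t=2\varepsilon\sinh t+O(g\eta),\qquad dZ_j=-2\varepsilon n_a(1+\cosh t)(1+O(\eta))\,dt .$$

Consequently, $2\psi_Z=-\bar n_a\tanh(t/2)+O(\eta)$, and

$$\Xi=-2i\varepsilon n_a\big[(1-\cos\theta)+(1+\cos\theta)+O(\eta)\big]\,d\theta .$$

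Thus $\int_{\gamma_e}\Xi=4\pi i\varepsilon n_a+O(g\eta)=2\pi ig\,(f_an_a+O(\eta))$. Substituting into (5.4) gives (5.2).

Under the assumptions of the last claim, the $Z_j$ define a single map $Z:\Sigma\to\mathcal C$. Then $Y=\operatorname{Im}Z$ on $S$, and $\Xi$ is a closed form on all of $\Sigma$. On the bed, $\Xi$ is real. Also, $\int_S(Y+P)\,dY=0$. The imaginary part of Stokes' formula on $\Sigma$, together with (5.3), gives

$$\operatorname{Im}\int_SM\mu\,dZ=0,$$

which is the claim. If $L=\infty$, we first truncate $\Sigma$ by two distant vertical segments. Their contributions cancel in the limit, by Proposition 4.1. ∎

Let $\Phi_g(\xi)$ be the list consisting of $\Lambda-L$ (if $L<\infty$), all the $\alpha_e$ and $\beta_e$, and all the $\mathcal F_j$, with the real part of $\mathcal F_1$ omitted. If there are $E$ contacts, $\Phi_g$ has $2m+3E$ real components, or one fewer if $L=\infty$. This is exactly the dimension of $\mathcal V$.

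By Proposition 4.1, $\Phi_g$ is continuous. As $g\to0$, it converges uniformly to the smooth map $\Phi_0$ given by the leading terms of (5.1) and (5.2).

**Lemma 5.2.** *We have $\Phi_0(\xi^0)=0$, and $D\Phi_0(\xi^0)$ is invertible.*

*Proof.* The first statement is (1.1). Let $\dot\xi$ be in the kernel of $D\Phi_0(\xi^0)$. Then $\dot\ell=0$. The linearizations of $\alpha_e$ and $\beta_e$ give

$$\dot n_{e^-}=-\dot n_{e^+},\qquad D\Gamma_e\,\dot c=0,\qquad \dot n_a=D\nu_a\,\dot c,$$

and they determine all the $\dot p_a$ in terms of $\dot c$.

Next, using $\sum_{a\in A_j}\tau_a=0$ and $\tau_{a'}=-\tau_a$, we have the identity

$$
\operatorname{Re}\sum_{j\ge1}\sum_{a\in A_j}(f_a-i\tau_a)n_a
=\sum_ef_e\operatorname{Re}(n_{e^-}+n_{e^+})
+\sum_e\tau_{e^-}\operatorname{Im}\big(c_{j(e^-)}+p_{e^-}-c_{j(e^+)}-p_{e^+}\big).
$$

The right side vanishes to first order along $\dot\xi$. Hence the omitted equation also holds to first order, and $(\dot c,\dot f)$ solves the linearization of (1.1). Since $\operatorname{Re}\dot c_1=0$, non-degeneracy gives $\dot c=0$ and $\dot f=0$. Thus $\dot\xi=0$. ∎

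We may assume that $\xi^0$ is the only zero of $\Phi_0$ in $\mathcal V$. By the Brouwer degree, $\Phi_g$ has a zero $\xi_g$ for every small $g$, and $\xi_g\to\xi^0$.

For $\xi=\xi_g$, the maps $Z_j$ define a holomorphic immersion $Z:\Sigma\to\mathcal C$. By Lemma 5.1, the omitted component vanishes as well, so $\mu=0$. It remains to exclude self-intersections.

**Lemma 5.3.** *For $\xi=\xi_g$ and small $g$, the map $Z$ is injective.*

*Proof.* We use the Noshiro–Warschawski criterion: a holomorphic function whose derivative has positive real part on a convex set is injective there. Indeed, its difference quotients are averages of the derivative.

**Step 1: the necks.** We show that $Z$ is injective on the rectangle $\{|w|,|w'|\le\rho_1\}\subset N_e$, for some $\rho_1>0$ independent of $g$. Let $\hat Z=-\bar n_a(Z_j-Z_j(o_e))$ and $q=w+w'$. By (2.1) and (4.3),

$$\frac{d\hat Z}{dt}=(2\varepsilon+q)\big(1-\kappa w-\kappa'w'+O(r^2+\eta)\big).$$

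Integrating from $t=0$, we get

$$\hat Z=2\varepsilon(t+\sinh t)+O(r^2+\eta r)=w-w'+O(r^2+\eta).\tag{5.5}$$

Set $W=\hat Z+\frac14(\kappa-\kappa')\hat Z^2$ and $\bar\kappa=(\kappa+\kappa')/2$. At least one of the two bodies is a disc, so $\bar\kappa\in\{1/2,1\}$. We compute

$$\frac{dW}{dt}=(2\varepsilon+q)\big(1-\bar\kappa q+O(r^2+\eta)\big).$$

Since $0\le\operatorname{Re}q\le1/2$,

$$\operatorname{Re}(q-\bar\kappa q^2)=\bar\kappa|q|^2+(1-2\bar\kappa\operatorname{Re}q)\operatorname{Re}q\ge\tfrac12|q|^2\ge\tfrac12r^2-2\varepsilon^2 .$$

Using also $|2\varepsilon+q|\le2r$, we obtain

$$\operatorname{Re}\frac{dW}{dt}\ge\varepsilon+\tfrac12r^2-C(\varepsilon r+r^3+\eta r).$$

Now, $C\eta r\le r^2/4+C^2\eta^2$ and $\eta^2=o(\varepsilon)$. So the right side is positive if $\rho_1$ and $g$ are small. Thus $W$ is injective on the rectangle, and hence so is $\hat Z$. The image has diameter $O(\rho_1)<L$, so injectivity persists in $\mathcal C$.

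**Step 2: conclusion.** Suppose that, along a sequence $g\to0$, there are points $Q_g\ne Q_g'$ with the same image. We use (4.4) and pass to a subsequence.

- If the images tend to infinity, both points lie in the same end of the strip. This end is convex and $\operatorname{Re}Z_0'>0$ on it, a contradiction.
- If the images converge to a point that is not a contact, both points converge to the same point of one $D_j$, different from the $p_a$. On a fixed convex neighbourhood of it, $Z_j'\to1$, again a contradiction.
- If the images converge to a contact $e$, both points eventually lie in the rectangle of Step 1, which is impossible. ∎

*Proof of Theorem 1.2.* Take $\xi=\xi_g$. Let $\Omega_g$ be the image under $Z$ of the interior of $\Sigma$, and let $\psi_g=\psi\circ Z^{-1}$.

By Lemma 5.3 and (4.4), $Z$ is a proper embedding, and it maps the bed onto $\mathcal B$. Since $\Omega_g$ is connected and disjoint from $\mathcal B$, it lies above $\mathcal B$. As $|dZ|=e^u\lambda$, $Y=\operatorname{Im}Z$ and $\mu=0$, equations (4.1) and (4.2) are precisely $(W_g)$. The conditions at infinity follow from Proposition 4.1.

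If $\phi\in C^{k,1/3}$, then $\psi\in C^{k+2,1/3}$ and $Z\in C^{k+1,1/3}$. Solving (4.2) for $e^\phi$ then gives $\phi\in C^{k+1,1/3}$. By induction, the solution is smooth.

The number of bubbles is determined by the topology of $\Sigma$, described in Section 2.1. Statement 1 follows from (4.4) and $\xi_g\to\xi^0$. Statement 2 follows from the same facts, together with the bound $\psi-\Psi=O(g^{2/3})$ given by Lemma 3.2.

For statement 3, take $z_{e,g}=Z(o_e)$ and use (5.5) with $2\varepsilon=f_eg$. For bounded $t$, this gives the convergence to the hairpin. It also gives $|\hat Z|\ge r/4$ when $r/g$ is large and $r$ is small. By (4.4), the rest of $\Sigma$ is mapped at a fixed positive distance from $z_{e,g}$. So no other part of $\Omega_g$ survives in the rescaled limit. ∎

## 6. Examples of piles

A *column* on disc $j$ is a set of discs with centres $c_j+2i,\dots,c_j+2ki$ that touch no other body. It is balanced by the forces $k,\dots,1$, and its only effect is to multiply the weight of disc $j$ by $k+1$.

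Columns do not affect non-degeneracy either. The linearized equation for the top disc is $\dot f\nu+f\dot\nu=0$ with $\dot\nu\perp\nu$, so $\dot f=\dot\nu=0$. Proceeding downwards, we find that the column moves rigidly with disc $j$. In what follows, we therefore replace columns by weights.

**Proposition 6.1.** *Let $L=\infty$. Start from one disc on the floor, and add one or more discs in succession. Assume that each new disc touches exactly two earlier bodies, and that these touch each other. Finally, add any columns. If $P=-s$ in every cavity and $s$ is large, the resulting pile is balanced and non-degenerate.*

*Proof.* Let $m$ be the number of discs outside the columns. They have $2m-1$ contacts. They form $m-1$ cavities, each bounded by three mutually tangent bodies, and every contact lies on the boundary of one of them.

The two contact directions of each new disc are independent. By induction, the kernel of $\dot c\mapsto(D\Gamma_e\,\dot c)_e$ consists of the horizontal translations, so this map is onto $\mathbb R^{2m-1}$. Up to sign, its transpose is

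$$f\mapsto\Big(\sum_{a\in A_j}f_a\nu_a\Big)_j .$$

Hence the transpose is injective, and its range contains every vertical load. Thus (1.1) has a solution $f^*$ when $P=0$, possibly with negative entries.

Consider one cavity, with $P=-s$. It meets each adjacent disc along an arc from $\nu_a$ counterclockwise to $\nu_{\tilde a}$. The angle of this arc is $\theta=\pi/2$ if the cavity is bounded by the floor, and $\theta=\pi/3$ otherwise. Its contribution to the balance equation of that disc is

$$\frac{is}{\pi}(\nu_{\tilde a}-\nu_a)=-\frac s\pi\tan\frac\theta2\,(\nu_a+\nu_{\tilde a}).$$

This is cancelled by adding $\frac s\pi\tan\frac\theta2$ to the forces at the three contacts of the cavity. Doing so for every cavity, we obtain positive forces once $s$ is large.

In the linearized system, $D\Gamma_e\,\dot c=0$ forces $\dot c$ to be a horizontal translation. Then $\dot\nu_a=0$, and the injectivity of the transpose gives $\dot f=0$. ∎

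*Proof of Corollary 1.3.* Take the discs with centres $2k+i$, for $k=0,\dots,b$, and one more with centre $2b+3i$. This pile has $b$ cavities. By Proposition 6.1, Theorem 1.2 applies to it.

Suppose that, along a sequence $g\to0$, the outer surface is symmetric about a line $x=x_g$. Its highest points converge to $2b+4i$, so $x_g\to2b$. The limiting curve is then symmetric about $x=2b$. However, it contains $2i$ and not $4b+2i$, a contradiction. ∎

**Remark 6.2.** Let $L=\infty$ and $P\equiv0$. Multiply the real part of the $j$-th balance equation by $\operatorname{Re}c_j$ and sum over $j$. This gives $\sum_ef_e(\operatorname{Re}\nu_{e^-})^2=0$. So all contact directions are vertical, and the pile has no cavities. In the periodic case this obstruction disappears, because neighbouring periods can push against each other.

*Proof of Corollary 1.4.* We build an arcade with $b$ arches. For $k=1,\dots,b$, define $\theta_k\in(\pi/6,\pi/2)$ by $\tan\theta_k=2b/k$, and set

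$$x_0=0,\qquad x_k=x_{k-1}+4\sin\theta_k,\qquad L=x_b .$$

Place *piers* with centres $x_k+i$, and *keystones* with centres

$$\tfrac12(x_{k-1}+x_k)+i(1+2\cos\theta_k).$$

On the $k$-th keystone, put a column of $k-1$ discs, so that the keystone carries a total weight $k$. Since $\sin\theta_k>1/2$ and $\cos\theta_k>0$, there are no overlaps. Outside the columns, the only contacts are those of each pier with the floor and of each keystone with its two piers. There are $b$ cavities, and we take $P\equiv0$.

The $k$-th keystone is balanced by two equal positive forces, whose horizontal component is $F_k=\frac k2\tan\theta_k=b$. As $F_k$ does not depend on $k$, the horizontal forces on each pier cancel. The floor supplies the positive vertical force that is needed. So the pile is balanced.

In the linearized system, the piers stay on the floor and each arch remains isosceles. The balance of the keystones gives

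$$\dot F_k=\frac{k\,\dot\theta_k}{2\cos^2\theta_k}.$$

The horizontal balance of the piers shows that all the $\dot F_k$ are equal, so the $\dot\theta_k$ have a common sign. Since $L$ is fixed, $\sum_k\cos\theta_k\,\dot\theta_k=0$. Hence all the $\dot\theta_k$ vanish, $\dot c$ is a horizontal translation, and $\dot f=0$. The pile is non-degenerate, and Theorem 1.2 applies.

Suppose that the outer surface is symmetric along a sequence $g\to0$. Then so is its limit, and the reflection permutes the unit circles that contain arcs of the limit. The centre of each keystone lies at a height shared by no other centre. The reflection must therefore fix all $b$ keystones, which lie on distinct vertical lines. A reflection of the cylinder fixes only two vertical lines, so $b\le2$. ∎

## References

[1] M. Cadiot, S. Haziot, *Global bifurcation and the constructive existence of overhanging periodic steady water waves*, arXiv:2607.13567.

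[2] A. Cerezo, I. Fernández, P. Mira, *On the classification of Serrin planar domains*, arXiv:2601.09649.

[3] R. M. Chen, K. Varholm, S. Walsh, M. H. Wheeler, *Vortex-carrying solitary gravity waves of large amplitude*, arXiv:2404.08074.

[4] W. Craig, P. Sternberg, *Symmetry of solitary waves*, Comm. Partial Differential Equations 13 (1988), 603–633.

[5] J. Dávila, M. del Pino, M. Musso, M. H. Wheeler, *Overhanging solitary water waves*, arXiv:2409.01182.

[6] S. A. Dyachenko, V. M. Hur, *Stokes waves with constant vorticity: folds, gaps and fluid bubbles*, J. Fluid Mech. 878 (2019), 502–521.

[7] D. Gilbarg, N. S. Trudinger, *Elliptic partial differential equations of second order*, Springer, 2001.

[8] L. Hauswirth, F. Hélein, F. Pacard, *On an overdetermined elliptic problem*, Pacific J. Math. 250 (2011), 319–334.

[9] V. M. Hur, *Symmetry of solitary water waves with vorticity*, Math. Res. Lett. 15 (2008), 491–509.

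[10] V. M. Hur, M. H. Wheeler, *Overhanging and touching waves in constant vorticity flows*, J. Differential Equations 338 (2022), 572–590.

[11] N. Kapouleas, *Complete constant mean curvature surfaces in Euclidean three-space*, Ann. of Math. 131 (1990), 239–330.

[12] V. Kozlov, E. Lokharu, M. H. Wheeler, *Nonexistence of subcritical solitary waves*, Arch. Ration. Mech. Anal. 241 (2021), 535–552.

[13] A. F. Teles da Silva, D. H. Peregrine, *Steep, steady surface waves on water of finite depth with constant vorticity*, J. Fluid Mech. 195 (1988), 281–302.

[14] M. Traizet, *An embedded minimal surface with no symmetries*, J. Differential Geom. 60 (2002), 103–153.

[15] J.-M. Vanden-Broeck, *New families of steep solitary waves in water of finite depth with constant vorticity*, Eur. J. Mech. B Fluids 14 (1995), 761–774.

[16] Y. Wang, S. Yan, M. Zhou, *Asymmetric periodic water waves in finite depth*, arXiv:2609.08150.
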